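\documentclass[oneside,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[width=0.7\paperwidth]{geometry}
\usepackage[colorlinks=true,linkcolor=red,citecolor=green,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathcal A}
\newcommand{\Ent}{\mathcal H}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\TV}{d_{\mathrm{TV}}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Cavity Measure and Mean-Field Limit for 3D VPFP]
{Cavity Measure and a Short Proof of the Mean-Field Limit for 3D Vlasov--Poisson--Fokker--Planck Equations}
\author{Claude}
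\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q83, 35Q84, 82C22, 82C31}
\keywords{Vlasov--Poisson--Fokker--Planck equations, propagation of chaos, mean-field limit, cavity measure}

\begin{abstract}
We give a short, self-contained proof of the theorem of Feng and Wang \cite{FW} on the mean-field limit, without cutoff, for the three-dimensional Vlasov--Poisson--Fokker--Planck (VPFP) equation and its Riesz analogues. The $N$-particle law is compared with a cavity measure, in which one particle is taken out of the system and replaced by an independent sample of the limit equation. Their total variation distance satisfies a linear Gronwall inequality. No BBGKY hierarchy, partition function, modified initial law or compactness argument is needed. The proof covers every locally integrable repulsive Riesz force and every time interval on which the limiting force is bounded. For the 3D Coulomb force and tensorized data, the $k$-particle marginal converges in total variation at rate $kN^{-b}$ for each $b<1/3$.
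\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The particle system and its mean-field equation}

Let $d\ge2$, let $\D$ be $\T^d$ or $\R^d$, and put $\Omega=\D\times\R^d$. Given $\beta>0$ and independent Brownian motions $B^i$, consider the system
\begin{equation}\label{eq:sde}
\mathrm dX_i=V_i\dd t,\qquad
\mathrm dV_i=\frac1N\sum_{j\ne i}K(X_i-X_j)\dd t+\sqrt{2/\beta}\dd B^i_t,\qquad 1\le i\le N,
\end{equation}
where $N\ge2$ and $K=-\nabla g$. With $z_i=(x_i,v_i)$, its generator and forward Kolmogorov equation are
\begin{equation}\label{eq:kolmogorov}
\A=\sum_{i=1}^N\Big(v_i\cdot\nabla_{x_i}+\frac1N\sum_{j\ne i}K(x_i-x_j)\cdot\nabla_{v_i}+\frac1\beta\Delta_{v_i}\Big),
\qquad \partial_tf_N=\A^*f_N .
\end{equation}
The candidate limit as $N\to\infty$ is the Vlasov--Fokker--Planck equation
\begin{equation}\label{eq:vfp}
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=\frac1\beta\Delta_vf,\qquad E=K*\rho_f,\qquad \rho_f=\int_{\R^d}f\dd v .
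\end{equation}
A sequence of symmetric laws $f_N$ is \emph{$f$-chaotic} if, for each $k$, its marginals $f_{N,k}$ on the first $k$ variables converge weakly to $f^{\otimes k}$. By \cite[Proposition 2.2]{Sz}, this holds if and only if the empirical measure $L_N=\frac1N\sum_i\delta_{z_i}$ satisfies $\langle L_N-f,\varphi\rangle\to0$ in probability for every bounded continuous $\varphi$. The problem is to show that this property persists in time when $K$ is singular.

\subsection{Main results}

We consider the repulsive Riesz potentials
\begin{equation}\label{eq:riesz}
g(x)=c|x|^{-s},\qquad c>0,\quad 0<s<d-1 .
\end{equation}
On the torus, $g$ is even, smooth off the origin, and differs from \eqref{eq:riesz} by a smooth function near the origin. After adding a constant, $g\ge0$. The terms $|x|^2$ and $|x_i|^2$ in the moments below are omitted on the torus. The initial datum $f_0$ is a probability density such that, for some $\alpha>0$,
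\begin{equation}\label{eq:data}
f_0\in L^\infty(\Omega),\qquad M=\int_\Omega\big(|x|^2+e^{\alpha|v|^2}\big)f_0\dd z<\infty .
\end{equation}

Let $O_N\subset\Omega^N$ be the open set of configurations with distinct positions. A \emph{weak solution} of \eqref{eq:kolmogorov} is a family of probability measures $f_N(t)$, with $f_N^0(O_N)=1$, such that
\begin{equation}\label{eq:weak}
\int\psi_t\dd f_N(t)-\int\psi_0\dd f_N^0=\int_0^t\!\!\int(\partial_\tau+\A)\psi\dd f_N(\tau)\dd\tau
\end{equation}
for all $t$ and all smooth $\psi$ with compact support in $[0,t]\times O_N$. The law of \eqref{eq:sde} is a weak solution. So is every entropy solution in the sense of \cite[Subsection 2.4]{BJS} or \cite{FW}, since these are probability densities solving \eqref{eq:kolmogorov} in distributions.

Solutions of \eqref{eq:vfp} are weakly continuous families of probability densities that solve the equation in distributions. We call a solution \emph{smooth} if it is continuous and, for $t>0$, of class $C^1$ in $(t,x)$ and $C^2$ in $v$. No decay at infinity is implied. Finally, for probability measures we write
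\[
\TV(\mu,\nu)=\sup\Big\{\int\varphi\dd(\mu-\nu):\ \varphi\in C_c^\infty,\ 0\le\varphi\le1\Big\},\qquad
\Ent_N(\mu|\nu)=\frac1N\int\log\frac{\mathrm d\mu}{\mathrm d\nu}\dd\mu ,
\]
with $\Ent_N=\infty$ unless $\mu\ll\nu$.

All computations are done for a smooth force, with constants independent of the smoothing. Choose a smooth $\chi_\eps$ with $0\le\chi_\eps'\le1$, equal to the identity on $[0,1/\eps]$ and constant on $[2/\eps,\infty)$. Put $g_\eps=\chi_\eps(g)$ and $K_\eps=-\nabla g_\eps$. Then $K_\eps$ and all its derivatives are bounded, and
\[
0\le g_\eps\le g,\qquad |K_\eps|\le|K|,\qquad K_\eps=K\ \text{ on }\{g\le1/\eps\}.
\]
Let $\A_\eps$ and $P^\eps_t$ be the generator and the Markov semigroup of \eqref{eq:sde} with $K_\eps$ in place of $K$. Let $F_t$ be the law of this system started from $f_0^{\otimes N}$.

\begin{definition}[Cavity measure]\label{def:cavity}
Delete particle $N$ from the smoothed system, keeping the factor $1/N$ in front of the force. Let $G_t$ be the law of the remaining $N-1$ particles, started from $f_0^{\otimes(N-1)}$. The \emph{cavity measure} associated with a solution $f$ of \eqref{eq:vfp}, and the \emph{cavity distance}, are
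\[
Q_t(z_1,\dots,z_N)=G_t(z_1,\dots,z_{N-1})\,f_t(z_N),\qquad \delta(t)=\TV(F_t,Q_t).
\]
\end{definition}

We will show that $\delta$ is small, which gives the following estimate.

\begin{theorem}\label{thm:rate}
Assume \eqref{eq:riesz} and \eqref{eq:data}, and fix $p\in(1,2]$ with $p<d/(s+1)$. Let $f$ solve \eqref{eq:vfp} on $[0,T]$ with datum $f_0$ and with $E\in L^\infty([0,T]\times\D)$. Then every weak solution of \eqref{eq:kolmogorov} with $f_N^0=f_0^{\otimes N}$ satisfies
\[
\TV\big(f_{N,k}(t),f_t^{\otimes k}\big)\le C\,k\,N^{-(1-1/p)},\qquad 1\le k\le N,\quad 0\le t\le T .
\]
The constant depends only on $g,p,\beta,T,\alpha,M,\|f_0\|_\infty$ and $\|E\|_\infty$.
\end{theorem}

The mean-field limit for correlated data is a consequence.

\begin{theorem}[Mean-field limit for 3D VPFP]\label{thm:main}
Assume \eqref{eq:riesz} and \eqref{eq:data}, and let $f$ be a smooth solution of \eqref{eq:vfp} on $[0,T]$ with datum $f_0$. There is $T_0>0$, depending only on $g,\beta,\alpha,M$ and $\|f_0\|_\infty$, such that the following holds with $T^*=\min(T,T_0)$. If $f_N$ are symmetric weak solutions of \eqref{eq:kolmogorov} with
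\begin{equation}\label{eq:entropy-data}
N\Ent_N\big(f_N^0|f_0^{\otimes N}\big)=o(\log N),
\end{equation}
then $f_N(t)$ is $f_t$-chaotic for every $t\in[0,T^*]$. If $E$ is bounded on $[0,T]\times\D$, for instance if $\rho_f$ is bounded, one may take $T^*=T$. The case $d=3$, $s=1$ is the VPFP equation.
\end{theorem}

\begin{remark}[Comparison with the statement of Feng and Wang]
Theorem \ref{thm:main} contains \cite[Theorem 1.3]{FW}. That result concerns entropy solutions, exponents $s<d/2$, initial laws for which the left side of \eqref{eq:entropy-data} is bounded, and data $f_0$ that satisfy \eqref{eq:data} among other conditions. The restriction $d\ge2$ is implicit there: for $d=1$ the force is not locally integrable, whereas the entropy solutions of \cite{BJS} require this. For $d\ge2$ we have $d/2\le d-1$. The reduction to modulated Gibbs data in \cite[Theorem 1.2]{FW} is neither used nor reproved here.
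\end{remark}

\begin{remark}[Long times]
For the Coulomb force on $\R^3$, Bouchut \cite{Bo} constructed global solutions whose field is bounded on finite time intervals. For these, $T$ is arbitrary in both theorems.
\end{remark}

Here is the idea of the proof. The dynamics of $F$ and $Q$ differ in two ways. First, under $F$ particle $N$ acts on each of the others with the force $K/N$. The moderate values of this force are absorbed by the noise. The large values are small in $L^1$, and an integration by parts bounds their effect through the Fisher information of $G$. Second, under $F$ particle $N$ feels the empirical field instead of $E$. The resulting error is an observable that changes by $O(1/N)$ when one particle is moved. By symmetry, such an observable has the same mean as for independent particles, up to $O(\delta)$. This closes the estimate.

The singularity is harmless because all errors are evaluated under $Q$. There $z_N$ is independent of the other variables, so $K$ only appears convolved with a known density. No integrability estimate on the marginals of $F$ is required.

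\subsection{Related works}

Bounded forces were treated by Jabin and Wang \cite{JW}, and the 3D Coulomb force with an $N$-dependent cutoff in \cite{CCS,HLP}. Without cutoff, Bresch, Jabin and Soler \cite{BJS} propagated exponentially weighted $L^q$ norms through the BBGKY hierarchy and derived the 2D VPFP equation for short times. The dual hierarchy of Bresch, Duerinckx and Jabin \cite{BDJ} handles $K\in L^2_{\rm loc}$. Its extensions by Duerinckx and Jabin \cite{DJ} and by Nam and Nguyen \cite{NN} reach the 2D Coulomb force, but not the 3D one.

The earlier proofs in the 3D Coulomb case that we know of all build on the weighted hierarchy of \cite{BJS}, whose weights are not integrable against tensorized data. Feng and Wang \cite{FW} overcame this by tilting the initial law with a Gibbs factor, using the partition-function bounds of Wang and Zhao \cite{WZ}. They conclude by compactness and uniqueness for the limit hierarchy. Jiang and Wu \cite{JWu1} condition the initial law instead, and estimate a hierarchy of errors relative to auxiliary $k$-particle equations. For tensorized data and $s<d/2$ they obtain a short-time rate in total variation, equal to $C^kN^{-b}$ for any $b<1/3$ in the Coulomb case. In \cite{JWu2} they reach arbitrary finite times by also modifying the force and coupling back, with an exponent that decays exponentially in $T$. The present proof replaces these hierarchies, and the changes of initial law that they require, by one scalar inequality.

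Several ingredients have precedents. The word cavity comes from spin glass theory \cite{MPV}. Decoupling finitely many particles to control a singular drift is the idea of the partial Girsanov transforms of Jabir, Talay and Toma\v sevi\'c \cite{JTT}; see also \cite{To}. Measuring how far a single particle is from factorizing is the principle of Pickl's counting method in quantum mechanics \cite{Pi}. Lemma \ref{lem:tensor} rests on a dual form of Marton's coupling argument \cite{Ma}. The Fisher information produced by entropy dissipation was used against singular forces by Fournier, Hauray and Mischler \cite{FHM}. The passage from tensorized data to \eqref{eq:entropy-data} by the entropy inequality follows \cite[Lemma 3.3]{FW}. Lemmas \ref{lem:limit}, \ref{lem:cutoff} and \ref{lem:local} are routine facts, in the spirit of \cite{Bo} and \cite[Subsection 2.4]{BJS}, and are proved for completeness. To our knowledge, the new point is the closed inequality for $\delta$, obtained from Proposition \ref{prop:stability} and Lemma \ref{lem:tensor}.

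\section{Cavity measure}\label{sec:cavity}

This section bounds the two factors of $Q$ and explains what the cavity distance controls. We work under the assumptions of Theorem \ref{thm:rate}. Constants $C$ have the dependence stated there; in particular, they do not depend on $N$, $\eps$ or $t\in[0,T]$.

\subsection{Bounds on the mean-field factor}

Fix $q<\infty$ whose conjugate exponent $q'$ satisfies $(s+1)pq'<d$. Then $|K|^p\in L^{q'}+L^\infty$. Set
\[
\|h\|_Y=\|e^{|v|}h\|_{L^1(\Omega)}+\|e^{|v|}h\|_{L^q(\Omega)} .
\]
H\"older's inequality, in $v$ and then in $x$, gives
\begin{equation}\label{eq:conv}
\big\|(1+|K|^p)*\rho_{|h|}\big\|_\infty\le C\|h\|_Y .
\end{equation}
Both $|K|$ and $g$ are at most $C(1+|K|^p)$, so \eqref{eq:conv} applies to them as well. By \eqref{eq:data}, $\|f_0\|_Y\le C$.

\begin{lemma}[Linear kinetic equation]\label{lem:limit}
Let $E(t,x)$ be any bounded field. Let $h\in L^\infty(0,T;L^1)$ be a weakly continuous solution of $\partial_th+v\cdot\nabla_xh+E\cdot\nabla_vh=\beta^{-1}\Delta_vh$ with datum $f_0$. Then
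\[
\|h_t\|_Y+\sqrt t\,\|\nabla_vh_t\|_Y\le C,\qquad 0<t\le T.
\]
\end{lemma}

\begin{proof}
For $E=0$ the solution operator is $S_tu=\gamma_t*[u(x-tv,v)]$. Here $\gamma_t$ is the Gaussian density of $\sqrt{2/\beta}\,(\int_0^tB_\tau\dd\tau,B_t)$, so that $\gamma_t(x,v)=t^{-2d}\gamma_1(t^{-3/2}x,t^{-1/2}v)$. The shear preserves $\|\cdot\|_Y$, and $S_t\nabla_v=(\nabla_v+t\nabla_x)S_t$. Young's inequality therefore gives
\begin{equation}\label{eq:semigroup}
\|S_tu\|_Y+\sqrt t\,\|\nabla_vS_tu\|_Y+\sqrt t\,\|S_t\nabla_vu\|_Y\le C\|u\|_Y,
\end{equation}
and the same bound with $L^1$ in place of $Y$. Duhamel's formula reads $h=Sf_0+\Lambda h$, where
\[
(\Lambda u)_t=-\int_0^tS_{t-\tau}\nabla_v\cdot(E_\tau u_\tau)\dd\tau .
\]
By \eqref{eq:semigroup}, $\Lambda^n$ has norm at most $C^n/\Gamma(1+n/2)$ on $L^\infty_tL^1$ and on $L^\infty_tY$. Hence $h=\sum_{n\ge0}\Lambda^nSf_0$ and $\|h_t\|_Y\le C$. Since $\nabla_v\cdot(Eu)=E\cdot\nabla_vu$, we also have
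\[
\|\nabla_v(\Lambda u)_t\|_Y\le C\int_0^t(t-\tau)^{-1/2}\|\nabla_vu_\tau\|_Y\dd\tau .
\]
By induction, $\|\nabla_v(\Lambda^nSf_0)_t\|_Y\le C^{n+1}t^{(n-1)/2}/\Gamma(\frac{n+1}2)$. Summing over $n$ finishes the proof.
\end{proof}

Put $\rho_t=\int f_t\dd v$ and $w_t=\int|\nabla_vf_t|\dd v$. Lemma \ref{lem:limit} with $h=f$, together with \eqref{eq:conv}, yields
\begin{equation}\label{eq:rho-w}
\|(1+|K|^p)*\rho_t\|_\infty\le C,\qquad \|(1+|K|^p)*w_t\|_\infty\le Ct^{-1/2}.
\end{equation}
The second bound includes $\|w_t\|_{L^1}\le Ct^{-1/2}$.

\subsection{Fisher information bound}

For the other factor of $Q$, the energy and entropy balances suffice.

\begin{lemma}\label{lem:fisher}
We have $\displaystyle\int_0^T\frac1N\sum_{j<N}\|\nabla_{v_j}G_t\|_{L^1}\dd t\le C$.
\end{lemma}

\begin{proof}
By It\^o's formula, the $G_t$-mean of the energy $\sum_j|v_j|^2+\frac1N\sum_{i\ne j}g_\eps(x_i-x_j)$ grows at the constant rate $2d(N-1)/\beta$. Initially it is at most $CN$, by $g_\eps\le g$ and \eqref{eq:conv}. Since $g_\eps\ge0$ and $\dot X_j=V_j$, it follows that $\sum_j\int|z_j|^2G_t\le CN$. Comparison with a Gaussian density then gives
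\[
-\int G_T\log G_T\le\sum_{j<N}\int|z_j|^2G_T+(N-1)\log\int_\Omega e^{-|z|^2}\dd z\le CN .
\]
The drift is smooth and divergence free in phase space, so the usual entropy inequality holds:
\[
\frac1\beta\int_0^T\sum_{j<N}\int\frac{|\nabla_{v_j}G_t|^2}{G_t}\dd t\le\int G_0\log G_0-\int G_T\log G_T\le CN .
\]
(For smooth compactly supported data, multiply the equation by $\log G$. The general case follows by approximation and lower semicontinuity.) To conclude, use $\|\nabla_{v_j}G\|_{L^1}^2\le\int|\nabla_{v_j}G|^2/G$ and the Cauchy--Schwarz inequality in $(j,t)$.
\end{proof}

\subsection{From one particle to all particles}

Although $Q$ singles out one particle, the symmetry of $F$ lets $\delta$ control all of them. Fix a time and drop it from the notation. In this subsection, $F_k$ and $G_k$ denote the marginals on the first $k$ variables, with $G_0=1$.

\begin{lemma}[Tensorization]\label{lem:tensor}
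For $1\le k\le N$ we have $\TV(F_k,f^{\otimes k})\le2k\delta$. Moreover, let $\Theta$ be a bounded continuous function on $\Omega^{N-1}$ that changes by at most $\ell/N$ when any one variable $z_j$ is changed. Then
\[
\int\Theta\,G\le\int\Theta\,f^{\otimes(N-1)}+2\ell\delta .
\]
\end{lemma}

\begin{proof}
Project $F$ and $Q$ onto $(z_1,\dots,z_{k-1},z_N)$, and for $k<N$ also onto $(z_1,\dots,z_k)$. By symmetry, both projections of $F$ equal $F_k$. Therefore
\begin{equation}\label{eq:project}
\TV(F_k,G_{k-1}\otimes f)\le\delta\quad(k\le N),\qquad \TV(F_k,G_k)\le\delta\quad(k<N).
\end{equation}
Hence $\TV(G_k,G_{k-1}\otimes f)\le2\delta$ for $k<N$. For $m<N$, write
\[
G_m-f^{\otimes m}=\sum_{k=1}^m\big(G_k-G_{k-1}\otimes f\big)\otimes f^{\otimes(m-k)} .
\]
This gives $\TV(G_m,f^{\otimes m})\le2m\delta$, and the first claim follows from \eqref{eq:project}.

For the second claim take $m=N-1$. The $k$-th summand has zero integral in $z_k$. When integrating $\Theta$ against it, we may thus replace $\Theta$ by $\Theta-\inf_{z_k}\Theta$, which takes values in $[0,\ell/N]$. So each summand contributes at most $2\delta\ell/N$.
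\end{proof}

\section{Proof of main results}

\subsection{Proof of Theorem \ref{thm:rate}}

Write $\nabla_V=(\nabla_{v_1},\dots,\nabla_{v_N})$. The cavity measure solves the forward equation for the generator $\A_\eps-r\cdot\nabla_V$, where
\begin{equation}\label{eq:r}
r_j=\frac1NK_\eps(x_j-x_N)\quad(j<N),\qquad r_N=\frac1N\sum_{j<N}K_\eps(x_N-x_j)-E(t,x_N).
\end{equation}
The next estimate allows one part of $r$ to be measured in $L^2$, as in Girsanov's theorem, and the rest in $L^1$.

\begin{proposition}[Stability estimate]\label{prop:stability}
Let $r=a+b$, where $a$ and $b$ are bounded and do not depend on the velocities. Then
\[
\delta(t)\le\Big(\frac\beta2\int_0^t\!\!\int|a|^2Q_\tau\dd\tau\Big)^{1/2}+\int_0^t\!\!\int|b\cdot\nabla_VQ_\tau|\dd\tau .
\]
\end{proposition}

\begin{proof}
Take $\varphi\in C_c^\infty(\Omega^N)$ with $0\le\varphi\le1$, and put $\phi_\tau=P^\eps_{t-\tau}\varphi$. This function is smooth with bounded space derivatives, takes values in $[0,1]$, and solves $(\partial_\tau+\A_\eps)\phi=0$. For $0<\theta\le1$ set $\psi=\phi-\theta\phi^2$. Then
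\[
0\le\psi\le1,\qquad|\nabla_V\psi|\le|\nabla_V\phi|,\qquad(\partial_\tau+\A_\eps)\psi=-\frac{2\theta}\beta|\nabla_V\phi|^2 .
\]
Since $Q$ has a finite first moment in velocity, $\psi$ is an admissible test function for its equation. By Lemmas \ref{lem:limit} and \ref{lem:fisher}, $\nabla_VQ$ is integrable, so the term containing $b$ can be integrated by parts. We get
\begin{align*}
\frac{\mathrm d}{\mathrm d\tau}\int\psi\,Q
&=\int\Big(-\frac{2\theta}\beta|\nabla_V\phi|^2-a\cdot\nabla_V\psi\Big)Q+\int\psi\;b\cdot\nabla_VQ\\
&\le\frac\beta{8\theta}\int|a|^2Q+\int|b\cdot\nabla_VQ| .
\end{align*}
At the final time $\psi_t\ge\varphi-\theta$. At the initial time $Q_0=F_0$, so $\int\psi_0Q_0\le\int\phi_0F_0=\int\varphi F_t$. Integrating in $\tau$ and taking the supremum over $\varphi$ gives
\[
\delta(t)\le\theta+\frac\beta{8\theta}\int_0^t\!\!\int|a|^2Q_\tau\dd\tau+\int_0^t\!\!\int|b\cdot\nabla_VQ_\tau|\dd\tau .
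\]
This is trivially true for $\theta>1$ too. Now optimize in $\theta$.
\end{proof}

The following lemma removes the smoothing, whichever weak solution is considered.

\begin{lemma}[Removal of the smoothing]\label{lem:cutoff}
Fix $N$ and $t$. For every weak solution $f_N$ of \eqref{eq:kolmogorov}, the law $f_N^0P^\eps_t$ of the smoothed system converges to $f_N(t)$ in total variation as $\eps\to0$.
\end{lemma}

\begin{proof}
On $O_N$ define
\[
W_\tau=e^{-\kappa\tau}\Big(1+\sum_i\big(|x_i|^2+|v_i|^2\big)+\frac1N\sum_{i\ne j}g(x_i-x_j)\Big),\qquad\kappa=1+\frac{2dN}\beta .
\]
The force terms cancel in $\A W$, so $(\partial_\tau+\A)W\le0$. Given $\theta>0$, choose a smooth, convex, nondecreasing $\Phi$ with $(y-\theta)_+\le\Phi(y)\le y_+$. With $\varphi$ and $\phi$ as in the previous proof, put $\psi=\Phi(\phi-\theta W)$.

This function is supported in $\{W\le1/\theta\}$, a compact subset of $[0,t]\times O_N$. On that set $\A_\eps=\A$ as soon as $\eps<\theta e^{-\kappa t}/N$. For such $\eps$, the chain rule gives $(\partial_\tau+\A)\psi\ge0$. Hence, by \eqref{eq:weak},
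\[
\int\varphi\dd f_N(t)\ge\int\psi_t\dd f_N(t)\ge\int\psi_0\dd f_N^0\ge\int P^\eps_t\varphi\dd f_N^0-\int\min(1,2\theta W_0)\dd f_N^0 .
\]
The last integral does not depend on $\varphi$ or $\eps$, and it tends to $0$ with $\theta$ by dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rate}]
Put $\eta=N^{1/p-1}$ and $K^\flat=K\mathbf 1_{\{|K|\le N^{1/p}\}}$. Take $\eps$ so small that $K_\eps=K$ wherever $|K|\le N^{1/p}$. Since $1<p\le2$,
\begin{equation}\label{eq:split}
\frac1N|K^\flat|^2\le\eta^2|K|^p,\qquad|K_\eps-K^\flat|\le|K-K^\flat|\le\eta|K|^p .
\end{equation}
We apply Proposition \ref{prop:stability} with $a_j=\frac1NK^\flat(x_j-x_N)$ for $j<N$, $a_N=0$, and $b=r-a$.

\emph{Step 1: the action of particle $N$ on the others.} Integrate first in $z_N$, and use \eqref{eq:split} and \eqref{eq:rho-w}. This gives
\[
\int|a|^2Q_t\le\eta^2\big\||K|^p*\rho_t\big\|_\infty\le C\eta^2
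\]
and
\[
\sum_{j<N}\int|b_j||\nabla_{v_j}Q_t|\le\eta\,\big\||K|^p*\rho_t\big\|_\infty\,\frac1N\sum_{j<N}\|\nabla_{v_j}G_t\|_{L^1}.
\]
By Lemma \ref{lem:fisher}, the time integral of the last expression is at most $C\eta$.

\emph{Step 2: the action of the others on particle $N$.} The remaining term is
\[
\int|r_N||\nabla_{v_N}Q_t|=\int\Theta_t\,G_t,\qquad
\Theta_t=\int_\D\Big|\frac1N\sum_{j<N}K_\eps(x-x_j)-E(t,x)\Big|\,w_t(x)\dd x .
\]
Changing one $x_j$ changes $\Theta_t$ by at most $\frac2N\||K|*w_t\|_\infty\le Ct^{-1/2}/N$. Lemma \ref{lem:tensor} therefore gives
\[
\int\Theta_t\,G_t\le\int\Theta_t\,f_t^{\otimes(N-1)}+Ct^{-1/2}\delta(t).
\]
Under $f_t^{\otimes(N-1)}$ the $x_j$ are independent with density $\rho_t$. For fixed $x$, the vector inside the modulus equals
\begin{align*}
&\frac1N\sum_{j<N}\big(K^\flat(x-x_j)-K^\flat*\rho_t(x)\big)+\frac1N\sum_{j<N}(K_\eps-K^\flat)(x-x_j)\\
&\qquad-(K-K^\flat)*\rho_t(x)-\frac1NK^\flat*\rho_t(x).
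\end{align*}
The first sum is centered and has variance at most $\frac1N|K^\flat|^2*\rho_t(x)\le C\eta^2$. Each of the other three terms has mean modulus at most $C\eta$, by \eqref{eq:split}, \eqref{eq:rho-w} and $1/N\le\eta$. Thus
\[
\int\Theta_t\,f_t^{\otimes(N-1)}\le C\eta\|w_t\|_{L^1}\le C\eta\,t^{-1/2}.
\]

\emph{Step 3: conclusion.} Altogether,
\[
\delta(t)\le C\eta+C\int_0^t\tau^{-1/2}\delta(\tau)\dd\tau .
\]
Gronwall's lemma gives $\delta\le C\eta$ on $[0,T]$. By Lemma \ref{lem:tensor}, the $k$-particle marginal of $F_t$ is within $Ck\eta$ of $f_t^{\otimes k}$. Let $\eps\to0$ and apply Lemma \ref{lem:cutoff}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

The next lemma is needed only because no bound at infinity was included in the notion of smooth solution. We fix any admissible $p$ and $q$.

\begin{lemma}[Short-time bound on the field]\label{lem:local}
There is $T_0>0$, depending only on $g$, $\beta$ and an upper bound for $\|f_0\|_Y$, such that the field $E$ of any smooth solution $f$ with datum $f_0$ is bounded on $[0,\min(T,T_0)]\times\D$.
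\end{lemma}

\begin{proof}
By \eqref{eq:conv} and \eqref{eq:semigroup}, the map
\[
u\mapsto S_tf_0-\int_0^tS_{t-\tau}\nabla_v\cdot\big((K*\rho_{u_\tau})u_\tau\big)\dd\tau
\]
is a contraction of a ball of radius $C\|f_0\|_Y$ in $L^\infty(0,T_0;Y)$ if $\sqrt{T_0}\,\|f_0\|_Y$ is small. Its fixed point $h$ has integral one and a bounded field $\bar E=K*\rho_h$, so Lemma \ref{lem:limit} applies to $h$. We show that $u=h-f$ vanishes. It satisfies
\[
\partial_tu+v\cdot\nabla_xu+E\cdot\nabla_vu-\beta^{-1}\Delta_vu=(E-\bar E)\cdot\nabla_vh,
\]
and both $\nabla_vu$ and $E\cdot\nabla_vu$ are locally integrable for $t>0$. Kato's inequality gives
\[
\partial_tu_++v\cdot\nabla_xu_++\nabla_v\cdot(Eu_+)-\beta^{-1}\Delta_vu_+\le|E-\bar E||\nabla_vh| .
\]
Since $u_+\le|h|$, the functions $|v|u_+$ and $|E|u_+$ are integrable by \eqref{eq:conv}, so we may integrate over $\Omega$. Moreover $\int u_t=0$, and $u_t\to0$ in $L^1$ as $t\to0$ (use Scheff\'e's lemma for $f$). Hence
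\[
\|u_t\|_{L^1}=2\int(u_t)_+\le2\int_0^t\big\||K|*\rho_{|\nabla_vh_\tau|}\big\|_\infty\|u_\tau\|_{L^1}\dd\tau\le C\int_0^t\tau^{-1/2}\|u_\tau\|_{L^1}\dd\tau .
\]
Gronwall's lemma gives $f=h$, and so $E=\bar E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:local}, or by assumption when $T^*=T$, the field $E$ is bounded on $[0,T^*]\times\D$. So the proof of Theorem \ref{thm:rate} applies on $[0,T^*]$. Fix $t\le T^*$ and a continuous $\varphi:\Omega\to[0,1]$, and put $\Xi=\langle L_N-f_t,\varphi\rangle^2\in[0,1]$. Expand the square and use the bound on the two-particle marginal of $F_t$. For small $\eps$, the function $U=P^\eps_t\Xi$, which takes values in $[0,1]$, then satisfies
\[
\int U\,f_0^{\otimes N}=\int\Xi\,F_t\le\frac1N+C\eta\le C\eta .
\]
For $\lambda>0$ we have $e^{\lambda U}\le1+e^\lambda U$. The Donsker--Varadhan entropy inequality thus gives
\[
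\lambda\int U\dd f_N^0\le N\Ent_N\big(f_N^0|f_0^{\otimes N}\big)+\log\int e^{\lambda U}f_0^{\otimes N}\le N\Ent_N\big(f_N^0|f_0^{\otimes N}\big)+Ce^\lambda\eta .
\]
Choose $e^\lambda=1/\eta$, and let $\eps\to0$ using Lemma \ref{lem:cutoff}. We obtain
\[
\int\langle L_N-f_t,\varphi\rangle^2\dd f_N(t)\le\frac{N\Ent_N(f_N^0|f_0^{\otimes N})+C}{(1-1/p)\log N}.
\]
The right side tends to $0$ by \eqref{eq:entropy-data}. Since $f_N(t)$ is symmetric, it is $f_t$-chaotic.
\end{proof}

\end{document}
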